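\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Liouville theorem beyond CR covariance]{A sharp Liouville theorem beyond CR covariance for fractional equations in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $u=K(u^p)$ in the Heisenberg group, where $K$ is a symmetric homogeneous kernel close to the CR covariant kernel of any given order. We show that there is no positive solution below the critical exponent, and exactly one, up to translations and dilations, at the critical exponent. No symmetry, decay or energy bound is assumed. The result applies to the CR covariant fractional sub-Laplacians. It also applies to spectral powers of order close to one of nearly isotropic sub-Laplacians, which have no conformal invariance. The proof combines a maximum principle for a plurisubharmonic extension with a localized Pohozaev identity.
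\end{abstract}

\section{Introduction and Main Results}

This paper deals with positive entire solutions of
\begin{equation}\label{P}
Pu=u^p\quad\text{in }\Hn,
\end{equation}
where $P$ is a power of order $s$ of a sub-Laplacian. There are two different ways to define such a power. One is the CR covariant operator $\mathcal P_s$ of \cite{BFM,FGMT}. The other is the spectral power $(-\Delta_A)^s$ of \cite{Fo,FF}, where $\Delta_A=\sum a_{ij}X_iX_j$ and $A$ is a positive definite symmetric matrix. The two agree, up to a constant, when $s=1$ and $A=I$. In general the spectral power is not covariant under the CR inversion. For both operators the critical exponent is $\frac{Q+2s}{Q-2s}$, where $Q=2n+2$.

Our starting point is the following result. A function is called cylindrical if it depends only on $(|z|,t)$.

\begin{Thm}[see Theorem 1.3 in \cite{CT}]\label{CT}
For $0<p<\frac{Q+1}{Q-1}$ the equation $\mathcal P_{1/2}u=u^p$ has no positive cylindrical solution in $C^2(\Hn)$.
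\end{Thm}

Its proof uses both the symmetry of $u$ and the CR covariance of the operator. We show that the first can be dropped, and that the sharp exponent survives a small loss of the second. It is convenient to work with the inverse of $P$.

\begin{Def}
Let $0<\alpha<Q$ and $\lambda=Q-\alpha$. A \emph{kernel of order $\alpha$} is a function $K(\xi)=k(\xi)|\xi|^{-\lambda}$, where $k\in C^1(\Hn\setminus\{0\})$ is positive and dilation invariant, and $k(\xi^{-1})=k(\xi)$. A \emph{solution} is a positive continuous function $u$ such that
\begin{equation}\label{I}
u(\xi)=K(u^p)(\xi):=\int_{\Hn}K(\eta^{-1}\xi)\,u(\eta)^p\,d\eta\quad\text{for all }\xi\in\Hn.
\end{equation}
\end{Def}

We put $p_\alpha=\frac{Q+\alpha}{Q-\alpha}$ and $\Sigma=\{|\xi|=1\}$. The set of solutions is invariant under the translations and dilations $u\mapsto \ell^{\alpha/(p-1)}u(\xi_0\delta_\ell\,\cdot)$. The covariant case is $k\equiv1$. In that case, for $p=p_\alpha$, there is the explicit solution
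\[
\omega(z,t)=c_{n,\alpha}\big((1+|z|^2)^2+t^2\big)^{-\lambda/4}.
\]
Our main result is the following.

\begin{Thm}\label{main}
Let $0<\alpha_0<Q$ and $M\ge2$. There is $\varepsilon_0=\varepsilon_0(n,\alpha_0,M)>0$ such that the following holds for every kernel with
\[
|\alpha-\alpha_0|+\|k-1\|_{L^\infty}<\varepsilon_0,\qquad \|k\|_{C^1(\Sigma)}\le M.
\]
\begin{itemize}
\item[(i)] If $0<p<p_\alpha$, then \eqref{I} has no solution.
\item[(ii)] If $p=p_\alpha$, then \eqref{I} has exactly one solution up to translations and dilations. It is comparable to $(1+|\xi|)^{-\lambda}$.
\item[(iii)] If $k$ is cylindrical, so is a translate of this solution.
\end{itemize}
\end{Thm}

By a solution of \eqref{P} we mean a positive continuous distributional solution. When $s<1$ we require $\int u\,(1+|\xi|)^{-Q-2s}<\infty$, so that the equation makes sense.

\begin{Cor}\label{cor}
There is $\varepsilon_1=\varepsilon_1(n)>0$ with the following property. Suppose that either
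\begin{itemize}
\item[(a)] $P=\mathcal P_s$ with $0<s<1$, or
\item[(b)] $P=(-\Delta_A)^s$ with $1-\varepsilon_1<s\le1$ and $|A-I|<\varepsilon_1$.
\end{itemize}
Then \eqref{P} has no solution for $1<p<\frac{Q+2s}{Q-2s}$. For $p=\frac{Q+2s}{Q-2s}$ it has exactly one, up to translations and dilations.
\end{Cor}

Case (a) removes the symmetry assumption from Theorem \ref{CT} for $p>1$. Case (b) is, as far as we know, new even for $s=1$, when $\Delta_A$ is a non-isotropic sub-Laplacian. We fall short of the natural statement for spectral powers, which would allow every $0<s\le1$ and every $A$. Our $\varepsilon_0$ and $\varepsilon_1$ come from a compactness argument and are not explicit.

Theorem \ref{main} will be deduced from the following statement about the covariant equation.

\begin{Thm}\label{main2}
Let $k\equiv1$, $0<\alpha<Q$ and $p\le p_\alpha$, and let $u$ be a bounded solution of \eqref{I}. Then $p=p_\alpha$, and a sequence of left translates of $u$ converges locally uniformly to a dilate of $\omega$.
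\end{Thm}

In the Euclidean space the corresponding results are due to Gidas and Spruck \cite{GS} and to Caffarelli, Gidas and Spruck \cite{CGS} for the Laplacian. For Riesz potentials see Chen, Li and Ou \cite{CLO} and Y.Y.~Li \cite{Li04}.

In the Heisenberg group most of the work concerns the standard sub-Laplacian. Subcritical nonexistence was proved by Birindelli and Prajapat \cite{BP} for cylindrical solutions, by Xu \cite{Xu} in a smaller range of exponents, and by Ma and Ou \cite{MO} in general. Jerison and Lee \cite{JL} classified the critical solutions of finite energy. The energy assumption was weakened in \cite{FV}, and removed in \cite{CLMR} for $n=1$ and in \cite{JLi,LLM} for $n\ge2$.

For the other orders, Frank and Lieb \cite{FL} found the optimizers of the Hardy--Littlewood--Sobolev inequality. A classification for the covariant integral equation is stated in \cite{PV}. A gap in a moving plane argument of that paper is pointed out in \cite{LZ}, and we do not rely on it. Less is known without covariance. For the Lane--Emden system, for instance, the results of \cite{WZ,ZCWZ} leave part of the subcritical range open when $n\ge2$.

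We use two tools. The first is an extension $U$ of $u$ to the Siegel domain such that $\log U$ is plurisubharmonic. For $\alpha=2$ such an extension, and the commutation of the complex Hessian with the linear operator, appear in the work of Liao and Zhou \cite{LZ}. They use it through a quadratic form identity. We construct it for all orders and apply a maximum principle to the quotient of two components of the Hessian. For a dilate of $\omega$ this quotient is constant and measures its width.

The second tool says that a bubble which is far from all the others can exist only if there are no others and the exponent is critical. It follows the analysis of isolated simple blow-up points of Schoen and Y.Y.~Li \cite{Li95}, and it uses only the symmetry and the homogeneity of $K$.

The plan of the paper is the following:
\begin{itemize}
\item Section 2 collects notation and elementary estimates;
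\item Section 3 constructs the plurisubharmonic extension;
\item Section 4 contains the maximum principle and the Pohozaev argument;
\item Section 5 proves Theorems \ref{main} and \ref{main2} and Corollary \ref{cor}.
\end{itemize}

\section{Preliminary facts on the Heisenberg group}

We write $\xi=(z,t)\in\C^n\times\mathbb R$, with
\[
(z,t)(z',t')=(z+z',t+t'+2\im z\cdot\bar z'),\qquad \delta_\ell(z,t)=(\ell z,\ell^2t).
\]
The gauge is $|\xi|=(|z|^4+t^2)^{1/4}$, and $d(\xi,\eta)=|\eta^{-1}\xi|$ is a distance. Its balls are denoted by $B_R(\xi)$, with $B_R=B_R(0)$. The fields $Z_j=\partial_{z_j}+i\bar z_j\partial_t=\frac12(X_j-iX_{n+j})$ and $T=\partial_t$ are left invariant.

We always assume $\frac12\le k\le2$, $\|k\|_{C^1(\Sigma)}\le M$ and $p\le p_\alpha$. The constants in this section are uniform for $\alpha$ in compact subsets of $(0,Q)$.

\begin{Lem}\label{morrey}
If \eqref{I} has a solution $u$, then $p>Q/\lambda$, and for all $\xi$ and $R>0$
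\begin{equation}\label{mor}
\frac1{R^Q}\int_{B_R(\xi)}u^p\le CR^{-\frac{\alpha p}{p-1}},\qquad
\int_{d(\eta,\xi)>R}\frac{u(\eta)^p}{d(\eta,\xi)^{\lambda}}\,d\eta\le CR^{-\frac{\alpha}{p-1}}.
\end{equation}
\end{Lem}

\begin{proof}
Let $m=\inf_{B_R(\xi)}u$. The equation gives $m\ge cR^{-\lambda}\int_{B_R(\xi)}u^p\ge cR^\alpha m^p$. For $p\le1$ this fails when $R$ is large. For $p>1$ it gives $m\le CR^{-\alpha/(p-1)}$, hence the first bound. The second follows by summing over dyadic annuli. If $p\le Q/\lambda$, the first bound gives $u^p\in L^1$. This contradicts the lower bound $u\ge c(1+|\xi|)^{-\lambda}$, which follows from \eqref{I}.
\end{proof}

\begin{Lem}\label{comp}
Every solution is of class $C^1$. Moreover, let $u_j$ be solutions for $(K_j,p_j)$, where $\alpha_j\to\alpha$, $k_j\to k$ uniformly and $p_j\to p$. Assume $u_j(0)\ge c>0$ and $u_j\le C$ in $B_{L_j}$, with $L_j\to\infty$. Then a subsequence converges locally uniformly to a bounded solution for $(K,p)$.
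\end{Lem}

\begin{proof}
We have $|K(\eta^{-1}\xi)-K(\eta^{-1}\xi')|\le Cd(\xi,\xi')\,d(\xi,\eta)^{-\lambda-1}$ when $d(\xi,\eta)\ge2d(\xi,\xi')$. Hence $K$ maps bounded functions with support in a fixed ball into $C^\kappa_{\rm loc}$, for some $\kappa>0$. Together with \eqref{mor} this gives the compactness statement.

Since $K$ commutes with right invariant vector fields, it also maps $C^1_c$ into $C^{1,\kappa}_{\rm loc}$. By interpolation it gains $\kappa$ derivatives in the H\"older spaces in between. The potential of the part of $u^p$ supported away from a point is $C^1$ near that point. Finitely many iterations give $u\in C^1$.
\end{proof}

The next lemma is a form of the doubling argument of \cite{PQS}.

\begin{Lem}\label{doubling}
Let $u$ be an unbounded solution. Then there are translated dilates $u_j$ of $u$, and numbers $L_j\to\infty$, such that $u_j(0)=1$ and $u_j\le2^\lambda$ in $B_{L_j}$. If $p=p_\alpha$, then also
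\begin{equation}\label{far}
L_j^\lambda\int_{|\eta|>L_j/2}|\eta|^{-\lambda}u_j^p\,d\eta\to\infty .
\end{equation}
\end{Lem}

\begin{proof}
Take $\xi_j$ with $u(\xi_j)\to\infty$ and put $\rho_j=|\xi_j|/2\to\infty$. Let $\eta_j$ maximize $(\rho_j-d(\xi,\xi_j))^\lambda u(\xi)$ in $B_{\rho_j}(\xi_j)$. Put $d_j=\rho_j-d(\eta_j,\xi_j)$ and $M_j=u(\eta_j)$. Then $d_j^\lambda M_j\ge\rho_j^\lambda u(\xi_j)$, and $u\le2^\lambda M_j$ in $B_{d_j/2}(\eta_j)$.

Let $\ell_j=M_j^{-(p-1)/\alpha}$, $u_j=M_j^{-1}u(\eta_j\delta_{\ell_j}\cdot)$ and $L_j=d_j/(2\ell_j)$. Since $\lambda(p-1)>\alpha$, we have $L_j\to\infty$. If $p=p_\alpha$, then $L_j^\lambda=2^{-\lambda}d_j^\lambda M_j^2$. The mass of $u^p$ in $B_1$ contributes at least $cM_j^{-1}\rho_j^{-\lambda}$ to the integral in \eqref{far}. So the product in \eqref{far} is at least $c\,u(\xi_j)$.
\end{proof}

We now turn to the operators of Corollary \ref{cor}. For $s<1$ they have the form
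\[
P\varphi(\xi)=\tfrac12\int\big(2\varphi(\xi)-\varphi(\xi\eta)-\varphi(\xi\eta^{-1})\big)J(\eta)\,d\eta,\qquad 0\le J\le C|\eta|^{-Q-2s};
\]
see \cite{RT,FF}. For $s\le1$ the inverse of $P$ is a kernel $K$ of order $2s$, smooth away from the origin. For $\mathcal P_s$ and for $-\Delta_I$ it is $c|\xi|^{2s-Q}$; see \cite{BFM,RT,Fo}.

\begin{Lem}\label{equiv}
For $p>1$, the solutions of \eqref{P} are those of \eqref{I}.
\end{Lem}

\begin{proof}
A solution of \eqref{I} solves \eqref{P} by Fubini's theorem. Conversely, let $u$ solve \eqref{P}. Let $\chi_R=\chi\circ\delta_{1/R}$ be cutoff functions increasing to $1$, with $\chi_R=1$ in $B_R$ and support in $B_{2R}$.

By convexity, $P(\chi_R^m)\le m\chi_R^{m-1}P\chi_R\le CR^{-2s}\chi_R^{m-1}$. Testing with $\chi_R^m$, for an integer $m\ge p/(p-1)$, and using H\"older's inequality, we get $\int_{B_R}u\le CR^{Q-2s/(p-1)}$.

Now let $0\le\varphi\in C_c^\infty$ and $E_R=P(\chi_RK\varphi)-\varphi=-P((1-\chi_R)K\varphi)$. For large $R$ we use the second expression in $B_{4R}$ and the first one outside. This gives $|E_R|\le CR^{-Q}(1+|\xi|/R)^{-Q-2s}$, so $\int u|E_R|\to0$. Testing with $\chi_RK\varphi$ yields $\int u^pK\varphi=\int u\varphi$, which is \eqref{I}.
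\end{proof}

\section{Plurisubharmonic extension}

In this section $k\equiv1$. We put
\[
N=n+1,\quad\gamma=\tfrac\alpha2,\quad\nu=\tfrac{N-\gamma}2,\quad\nu'=\tfrac{N+\gamma}2,
\]
so that $\lambda=4\nu$ and $p_\alpha=\nu'/\nu$. On $\C^{n+2}$ consider the Hermitian form of signature $(1,N)$
\[
\ip XY=X_{n+1}\bar Y_0+X_0\bar Y_{n+1}-2\sum_{j=1}^nX_j\bar Y_j ,
\]
the cone $\Gamma=\{\ip XX>0\}$, and the null vector $e=(0,\dots,0,1)$. A function on $\overline\Gamma\setminus\{0\}$ has \emph{weight} $\mu$ if $F(cX)=|c|^{-2\mu}F(X)$. We read such functions in two charts.

The \emph{Siegel chart} is $X=(1,z,\zeta)$ with $\zeta=|z|^2+\theta-it$ and $\theta\ge0$. We write $X=(\xi,\theta)$. Here $\ip XX=2\theta$, $\ip Xe=1$, and $|\ip XY|=d(\xi,\eta)^2$ for $X=(\xi,0)$, $Y=(\eta,0)$. Left translations of $\Hn$ are induced by unitary maps fixing $e$.

The \emph{ball chart} is $X=(1,Z)$ in an orthonormal basis, with $Z$ in the closed unit ball $\overline\D\subset\C^N$. Here $\ip XX=\varrho:=1-|Z|^2$. We put $S=\partial\D$. A function is called smooth if it is smooth on $\overline\D$.

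Let $\cH F=(\partial_a\bar\partial_bF)$ be the complex Hessian in $\C^{n+2}$. Its entries have weight $\mu+1$. Let $\Box F$ be its trace with respect to $\ip\cdot\cdot$, and let $\Lambda F=\cH F(e,e)$. In the Siegel chart $\Lambda=\frac14(\partial_\theta^2+\partial_t^2)$. We denote by $\cC_\mu$ the set of smooth positive functions of weight $\mu$ with $\cH F\ge0$ and $\Box F\ge0$.

The model functions are $\omega_o^\mu=|\ip Xo|^{-2\mu}$ with $o\in\Gamma$. They belong to $\cC_\mu$, because
\begin{equation}\label{model}
\cH\omega_o^\mu(v,v)=\mu^2|\ip vo|^2\,\omega_o^{\mu+1}.
\end{equation}

\begin{Lem}\label{point}
Let $U\in\cC_\mu$, $\mu>0$, and $\phi=\log U$. Define the vector $o$ by $\partial\phi(v)=-\ip vo$, and put $g=\ip eo$ and $h=-\Box\phi$. Let $p\ge1$ and $\beta\ge0$. In the Siegel chart, for $\theta>0$, the following holds.
\begin{itemize}
\item[(i)] $\cH\phi\ge0$, and $h$ is its trace on $X^\perp$. Moreover $\re g=-\frac12\partial_\theta\phi\ge0$ and
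\[
\Box U=(\ip oo-h)U\le C\theta^{-1}U,\qquad\Lambda U=(|g|^2+\Lambda\phi)U\le C\theta^{-2}U.
\]
\item[(ii)] $|\ip X{e'}|^{-2\beta}U^p\in\cC_{p\mu+\beta}$ for every $e'\in\Gamma$.
\item[(iii)] If $F=|X_0|^{-2\beta}U^p$ and $V=U^{p-1}$, then $\Lambda F\le p^2V\Lambda U$, and for all $b$
\begin{equation}\label{gain}
(\Box-b\Lambda)F=p^2V(\Box-b\Lambda)U+F\big[p(p-1)(h+b\Lambda\phi)+2p\beta\re g\big].
\end{equation}
\end{itemize}
\end{Lem}

\begin{proof}
Homogeneity gives $\ip Xo=\mu$ and $\cH\phi(X,\cdot)=0$. We have $\cH U/U=|\ip\cdot o|^2+\cH\phi$. Any $v$ can be changed by a multiple of $X$ so that $\ip vo=0$. Hence $\cH\phi\ge0$.

The form $-\ip\cdot\cdot$ is positive definite on $X^\perp$, and $h$ is the trace of $\cH\phi$ with respect to it. So $0\le h\le\ip oo\le\mu^2/2\theta$, and in particular $o\in\overline\Gamma$. The projection of $e$ on $X^\perp$ has squared length $1/2\theta$, so $\Lambda\phi\le h/2\theta$.

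Suppose $o_1,o_2\in\overline\Gamma$ and $\ip X{o_i}=\mu_i>0$. The Cauchy--Schwarz inequality on $X^\perp$ gives
\begin{equation}\label{CS}
\Big|\ip{o_1}{o_2}-\frac{\mu_1\mu_2}{2\theta}\Big|\le\frac{\mu_1\mu_2}{2\theta}.
\end{equation}
Applied to $e$ and $o$, this gives $\re g\ge0$ and $|g|\le\mu/\theta$. Since $g=-\partial_\zeta\phi$, (i) follows.

For $F=|\ip X{e'}|^{-2\beta}U^p$ and $e''=e'/\ip{e'}X$ we have
\[
\cH F/F=|\ip\cdot{po+\beta e''}|^2+p\,\cH\phi .
\]
Taking the trace,
\[
\Box F/F=p^2\,\Box U/U+p(p-1)h+2p\beta\re\ip{e''}o+\beta^2\ip{e''}{e''}.
\]
All the terms are nonnegative by \eqref{CS}, which proves (ii). The same formulas with $e'=e$ give (iii).
\end{proof}

For $F$ of weight $\nu'$ we define, in the ball chart,
\[
\cI F(X)=c_0\int_S|\ip XY|^{-2\nu}F(Y)\,d\sigma(Y),\qquad c_0=\frac{\Gamma(\nu')^2}{\Gamma(N)\Gamma(\gamma)},
\]
where $\sigma$ is the uniform probability measure and $\Gamma(\cdot)$ is Euler's function. With this constant $\cI1=1$ on $S$. The integrand has weight $\nu+\nu'=N$. Therefore $\cI$ commutes with the unitary group of $\ip\cdot\cdot$, and in the Siegel chart $d\sigma$ becomes a multiple of $d\eta$; see \cite[Appendix A]{FL}. In particular, on $\{\theta=0\}$ the operator $\cI$ is a multiple of $K$, and
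\begin{equation}\label{bub}
\cI\omega_o^{\nu'}=\ip oo^{-\gamma}\omega_o^\nu\quad\text{on }\partial\Gamma .
\end{equation}

Next we add two coordinates $X''\in\C^2$, with the form $\ip XY-2X''\cdot\bar Y''$. A function of weight $\nu'+1$ on $\overline\Gamma$ is then a function on the larger null cone. We let $\cR$ be $(\nu/\nu')^2$ times the operator $\cI$ of that null cone, with the same $\gamma$.

In the Siegel chart we regard functions of $(\xi,\theta)$ as functions on $\mathbb H^{n+2}$, through $\theta=|z''|^2$. Then $\cR$ is a positive multiple of the convolution with $|\cdot|^{-\lambda-4}$ on $\mathbb H^{n+2}$, and the Haar measure is a multiple of $\theta\,d\theta\,d\xi$. In the ball chart $\cR$ is symmetric with respect to $\varrho\,dZ$.

\begin{Lem}\label{oper}
There is a positive operator $\cE$, from weight $\nu'$ to weight $\nu$, which commutes with the unitary group and satisfies $\cE F\ge\cI F$ for $F\ge0$. If $F$ is smooth, then $\cE F$ is smooth, $\cE F=\cI F$ on $\partial\Gamma$, and
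\begin{equation}\label{inter}
\cH\,\cE F=\cR\,\cH F .
\end{equation}
In particular $\cE\,\cC_{\nu'}\subset\cC_\nu$. Moreover, with $\gamma_0=\min\{\gamma,1\}$, every $F\in\cC_{\nu'}$ and $U=\cE F$ satisfy, in the Siegel chart,
\begin{equation}\label{amp}
\theta^\gamma F/U\le C\,(\theta\,\Box U/U)^{\gamma_0}.
\end{equation}
\end{Lem}

\begin{proof}
Let $m_j=(\gamma)_j(N)_j/(\nu')_j^2$. Since $2\nu'=\gamma+N$, Malmst\'en's formula gives
\[
\log\frac{m_j}{c_0}=\int_0^\infty e^{-jy}\,\frac{(e^{-\gamma y/2}-e^{-Ny/2})^2}{y(1-e^{-y})}\,dy .
\]
The right side is the Laplace transform of a finite positive measure. Expanding the exponential, we see that $(m_j)$ is the moment sequence of a probability measure on $[0,1]$ with an atom $c_0$ at $1$. Let $\tau$ be the rotation invariant measure on $\overline\D$ for which $|Z|^2$ has this law.

If $\ip XX=1$, choose a unitary map $G$ with $G(1,0)=X$, and put
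\[
\cE F(X)=\int F(G(1,Z))\,d\tau(Z).
\]
We extend $\cE F$ with weight $\nu$. This operator is positive and covariant, and the atom gives $\cE F\ge\cI F$. For $a\in\D$,
\[
\int|1-Z\cdot\bar a|^{-2\nu'}d\tau=\sum_j\frac{(\nu')_j^2}{(N)_j\,j!}\,m_j|a|^{2j}=(1-|a|^2)^{-\gamma}.
\]
By covariance, $\cE\omega_o^{\nu'}=\ip oo^{-\gamma}\omega_o^\nu$ in $\Gamma$.

Compare this with \eqref{model} and \eqref{bub}, the latter in dimensions $n$ and $n+2$. We get \eqref{inter} and the boundary identity for $F=\omega_o^{\nu'}$. The span of these functions is dense in $C^2(\overline\D)$, because their derivatives in $a$ at $a=0$ give all the monomials. As $\cE1=1$ in the ball chart, both identities extend to all smooth $F$, with \eqref{inter} in the sense of distributions.

It follows that $\nu^2\cE F=(\cR\cH F)(X,X)$. This function is smooth. Indeed $\cR$ preserves smoothness on the larger sphere, and the smooth $U(2)$-invariant functions there are smooth on $\overline\D$, by Whitney's theorem on even functions.

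To prove \eqref{amp}, let $m(r)$ be the mean of $F$ on $\{|Z|^2=r\}$. It is nondecreasing. The mean of $\Box F$ is
\[
-r^{1-N}\varrho^{-\gamma}\big(r^N\varrho^{\gamma+1}m'\big)'+\nu'^2m,\qquad\varrho=1-r.
\]
Hence, for $q\ge0$,
\[
\int_\D\varrho^q\,\Box F=c\int_0^1r^{N-1}\varrho^q\big(\nu'^2m+(\gamma-q)rm'\big)\,dr .
\]
For $q=\gamma$ this is at least $cF(0)$. For $q=0$ it is at most $Cm(1)\le CU(0)$. For $q=1$ it is at most $C\,\cR\Box F(0)=C\,\Box U(0)$. H\"older's inequality gives $F\le C(\Box U)^{\gamma_0}U^{1-\gamma_0}$ at $Z=0$. By covariance the same holds wherever $\ip XX=1$, and this is \eqref{amp}.
\end{proof}

Let now $u$ be a bounded solution of \eqref{I}. Multiplying it by a constant, we may assume $u=\cI(u^p)$ on $\{\theta=0\}$. We put $\beta=\nu'-p\nu\ge0$.

We will use balls $\widehat B_R$ of $\mathbb H^{n+2}$, and we call such a ball \emph{high} if its centre has $|z''|\ge2R$. On a high ball $\theta\ge R^2$. Every other ball is contained in a set $B_{4R}(\xi_0)\times\{\theta\le9R^2\}$.

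\begin{Prop}\label{ext}
There is a function $U$ of weight $\nu$ on $\Gamma$ such that, with $F=|X_0|^{-2\beta}U^p$ and $V=U^{p-1}$, the following holds in the Siegel chart.
\begin{itemize}
\item[(a)] $\cI(u^p)\le U(\xi,\theta)\le u(\xi)$.
\item[(b)] $\cH U$ and $\cH F$ are locally integrable, $\cH U=\cR\cH F\ge0$, and $\Box U\ge0$. Parts (i) and (iii) of Lemma \ref{point} hold almost everywhere.
\item[(c)] $\theta^\gamma V\le C(\theta\,\Box U/U)^{\gamma_0}\le C$ almost everywhere.
\item[(d)] $\Lambda U$ is bounded.
\end{itemize}
\end{Prop}

\begin{proof}
Let $e_j=e+(1,0,1)/j\in\Gamma$, so that $|\ip X{e_j}|\downarrow|X_0|$. Define
\[
U_{0,j}(\xi,\theta)=\cI(u^p\mathbf 1_{B_j})(\xi,\theta+1/j),\quad F_{l,j}=|\ip X{e_j}|^{-2\beta}U_{l,j}^p,\quad U_{l+1,j}=\cE F_{l,j}.
\]
The function $U_{0,j}$ is a superposition of functions $\omega_o^\nu$. By Lemmas \ref{point} and \ref{oper}, all the $U_{l,j}$ belong to $\cC_\nu$. They increase with $j$. By induction on $l$, their values on $\{\theta=0\}$ increase to $u$. Since they are nonincreasing in $\theta$, we have $U_{l,j}\le u(\xi)$.

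Put $U_l=\lim_jU_{l,j}$. Then $U_{l+1}=\cE(|X_0|^{-2\beta}U_l^p)$ and $U_1\ge\cI(u^p)=U_0$. So $U_l$ increases to a limit $U$ satisfying (a).

In the ball chart $\int_SF\,d\sigma=c\,\cI(u^p)(1,0)<\infty$, and the functions $F_{l,j}$ are subharmonic. A diagonal sequence therefore gives $F^i\in\cC_{\nu'}$ with $F^i\le F$, such that $F^i\to F$ in $L^1(\D)$ and in $L^1(S)$, and $\cE F^i\to U$ in $L^1_{\rm loc}$. The inequalities $\cH U\ge0$, $\Box U\ge0$ and \eqref{amp} pass to the limit in the sense of distributions.

To pass to the limit in \eqref{inter} we check that no mass of $\varrho\,\cH F^i$ escapes to $S$. The means $m_i(r)$ of $F^i$ are nondecreasing and convex in $\log r$. The mean of the sum of the diagonal entries of $\cH F^i$ is $(r\partial_r+\nu')^2m_i+rm_i''+Nm_i'$. Integrating by parts, the mass of $\varrho\,\cH F^i$ in $\{|Z|^2>r_0\}$ is at most $C(m_i(1)-m_i(r_0))+C(1-r_0)$, for $r_0\ge\frac12$.

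For each fixed $l$ and almost every $r_0$, along a subsequence,
\[
\limsup_i\,\big(m_i(1)-m_i(r_0)\big)\le\int_SF\,d\sigma-m_l(r_0),
\]
because $F\ge F^l$. The right side is small if we take $l$ large and then $r_0$ close to $1$. As $\cR$ maps test functions to $C(\overline\D)$, we obtain $\cH U=\cR\cH F$, where $\cH F$ is a priori a measure.

Thus $\cH U\in L^1_{\rm loc}$. The function $U$ is subharmonic, and locally bounded above and away from zero, so $\nabla U\in L^2_{\rm loc}$. By mollification the chain rule holds almost everywhere for $\log U$ and $F$. This proves (b) and (c).

For (d), we claim that the mean of $\Lambda F$ on every $\widehat B_R$ is at most $CR^{-4-\alpha p/(p-1)}$. On high balls this follows from $\Lambda F\le C\theta^{-2}F$ and (c). For the other balls, take a cutoff $\chi(\xi,\theta)$ at scale $R$. Integrating by parts twice and using $F^i\le u(\xi)^p$, we get
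\[
\iint\chi\,\Lambda F^i\,\theta\,d\theta\,d\xi\le C\int_{B_{8R}(\xi_0)}u^p .
\]
The claim then follows from \eqref{mor}.

Let $\cR_1$ be $\cR$ with its kernel restricted to the unit ball. The claim gives $\Lambda U\le C+\cR_1\Lambda F$. Since $\Lambda F\le C\Lambda U$, we get $\Lambda F\le C+C\cR_1\Lambda F$. A sufficiently high power of $\cR_1$ has a bounded kernel with compact support. Iterating and using the claim again, $\Lambda F$ is bounded. Hence so is $\Lambda U$.
\end{proof}

\section{Maximum principle and Pohozaev identity}

We keep the notation of Proposition \ref{ext}. If $\Lambda F$ vanished identically, then $g=0$ and $U$ would not depend on $\theta$, contradicting (c). So $\Lambda U=\cR\Lambda F>0$, and we can define
\[
b_*=\operatorname*{ess\,inf}\frac{\Box U}{\Lambda U}\in[0,\infty).
\]
The following maximum principle says that this infimum is approached where $u$ is not small.

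\begin{Lem}\label{mp}
There is $\varepsilon>0$ such that $b_*$ is also the essential infimum of $\Box U/\Lambda U$ on the set $\Omega=\{u(\xi)\ge\varepsilon,\ \theta\le1/\varepsilon\}$.
\end{Lem}

\begin{proof}
Let $D=\{\Box U<(b_*+1)\Lambda U\}$. On $D$ we have $\Box U\le C\theta^{-2}U$, so (c) gives $V\le C\theta^{-\gamma-\gamma_0}$ there. Everywhere we have $V\le u(\xi)^{p-1}$. By \eqref{mor} and H\"older's inequality, the mean of $u^{p-1}$ on balls of radius $R$ is at most $CR^{-2\gamma}$.

We estimate the mean of $V\mathbf 1_D$ on $\widehat B_R$, for $R\ge1$ and a small $\delta>0$. On high balls we use the first bound. On the other balls we use the first bound where $\theta\ge R^{2-\delta}$, and the second where $\theta<R^{2-\delta}$. The mean is then at most
\[
CR^{-(2-\delta)(\gamma+\gamma_0)}+CR^{-2\gamma-2\delta}\le CR^{-2\gamma-\delta}.
\]
Put $V_\varepsilon=V\mathbf 1_{D\setminus\Omega}$. Summing over dyadic annuli,
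\[
\cR V_\varepsilon\le C\|V_\varepsilon\|_\infty R^{2\gamma}+CR^{-\delta}\quad\text{for all }R\ge1.
\]
Since $\|V_\varepsilon\|_\infty\to0$ as $\varepsilon\to0$, we can fix $\varepsilon$ with $p^2\cR V_\varepsilon\le\frac12$.

Let $b_*<b<b_*+1$ and $\varphi=(b\Lambda U-\Box U)_+$. This function is bounded, is not zero, and vanishes outside $D$. By \eqref{gain} and Proposition \ref{ext}(b), $\varphi\le p^2\cR(V\varphi)$. If $\varphi$ vanished almost everywhere on $\Omega$, we would get $\|\varphi\|_\infty\le\frac12\|\varphi\|_\infty$, which is impossible.
\end{proof}

From now on $K$ is again a general kernel, and we write $K(\xi,\eta)=K(\eta^{-1}\xi)$. We localize the dilations by means of contact vector fields, as in \cite{KR}. Let $\chi$ be a cutoff equal to $1$ in $B_1$ and supported in $B_2$. Put
\[
\psi=2t\,\chi\circ\delta_{1/r},\qquad a_j=\tfrac i2\bar Z_j\psi,\qquad W=\sum_j(a_jZ_j+\bar a_j\bar Z_j)+\psi T .
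\]
In $B_r$ the field $W$ is the generator of the dilations. Outside $B_{2r}$ it vanishes. Its divergence is $(n+1)T\psi$.

\begin{Lem}\label{poho}
Let $u$ be a solution, $f=u^p$, and
\[
\Pi(\xi,\eta)=(W_\xi+W_\eta)K(\xi,\eta)+\frac{\dv W(\xi)+\dv W(\eta)}{p+1}K(\xi,\eta).
\]
Then $|\Pi|\le CK$, with $C$ independent of $r$, and $\iint\Pi(\xi,\eta)f(\xi)f(\eta)=0$.
\end{Lem}

\begin{proof}
The second horizontal derivatives of $\psi$, and hence $T\psi$, are bounded independently of $r$. By left invariance it is enough to estimate $\Pi$ at $\eta=0$. Under the flow of $W$, the point $\eta^{-1}\xi=(z,t)$ moves with velocity
\[
\dot z=a(\xi)-a(0),\qquad\dot t=\psi(\xi)-\psi(0)-2\im\big((a(\xi)+a(0))\cdot\bar z\big).
\]
Taylor's formula on the group gives $\psi(\xi)-\psi(0)=4\im(a(0)\cdot\bar z)+O(|\xi|^2)$. So $\dot z=O(|\xi|)$ and $\dot t=O(|\xi|^2)$. By the homogeneity of $K$, $|\Pi|\le CK$.

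Let $\Phi_s$ be the flow of $W$ and $g_s=(\Phi_s)_*f-f$. By Lemma \ref{comp}, $g_s=O(s)$, with support in $B_{2r}$. We have
\[
\iint\big[K(\Phi_s\xi,\Phi_s\eta)-K(\xi,\eta)\big]f(\xi)f(\eta)=2\int g_su+\int g_sKg_s .
\]
We differentiate at $s=0$, using dominated convergence on the left. The derivative of the right side is $2\int f\,Wu=-\frac2{p+1}\int fu\,\dv W$. This is the identity.
\end{proof}

\begin{Prop}\label{iso}
Let $u_j$ be solutions for $(K_j,p_j)$, with $p_j\le p_{\alpha_j}$, $\alpha_j\to\alpha$ and $p_j\to p_\alpha$. Assume that $u_j\le C$ in $B_{L_j}$, where $L_j\to\infty$. Assume also that $u_j\to u_\infty$ locally uniformly, with $0<\int u_\infty^{p_\alpha}<\infty$.
\begin{itemize}
\item[(a)] If the $L_j$ are finite, then $L_j^{\lambda_j}\int_{|\eta|>L_j/2}|\eta|^{-\lambda_j}u_j^{p_j}\to0$.
\item[(b)] If $L_j=\infty$, then $p_j=p_{\alpha_j}$ and $u_j\le C(1+|\xi|)^{-\lambda_j}$ for large $j$.
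\end{itemize}
\end{Prop}

\begin{proof}
We omit the index $j$ and put $f=u^p$. Note that $\lambda p-Q$ is bounded below by a positive constant.

\emph{Step 1.} There is $\varepsilon>0$ such that
\begin{equation}\label{neu}
D\subset B_L,\quad\int_Df\le\varepsilon\quad\Longrightarrow\quad u\le2K(f\mathbf 1_{D^c}).
\end{equation}
Indeed, by H\"older's inequality, for every $\rho>0$,
\[
K(u^{p-1}\mathbf 1_D)\le C\rho^\alpha+C\varepsilon^{(p-1)/p}\rho^{Q/p-\lambda},
\]
and this is as small as we like. The triangle inequality gives
\[
K(\xi,\eta)K(\eta,\eta')\le CK(\xi,\eta')\big(K(\xi,\eta)+K(\eta,\eta')\big).
\]
So, for small $\varepsilon$, the operator $Sv=K(u^{p-1}\mathbf 1_Dv)$ satisfies $S1\le\frac12$ and $SK(\cdot,\eta')\le\frac12K(\cdot,\eta')$. Now $u=Su+K(f\mathbf 1_{D^c})$, and $u$ is bounded on $D$. Summing the Neumann series, as in \cite{FNV}, we obtain \eqref{neu}.

\emph{Step 2.} Fix a large $R_0$. Let $R\le L$ be the largest radius, possibly infinite, such that $\int_{B_R\setminus B_{R_0}}f\le\varepsilon$. Since $u_\infty^{p_\alpha}$ is integrable, $R\to\infty$. Put
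\[
H=\int_{|\eta|>R/2}|\eta|^{-\lambda}f ,
\]
with $H=0$ if $R=\infty$. By \eqref{mor}, $H\to0$. By \eqref{neu},
\begin{equation}\label{neck}
u\le C_1(|\xi|^{-\lambda}+H)\quad\text{for }2R_0\le|\xi|\le R/2,
\end{equation}
where $C_1$ does not depend on $R_0$.

\emph{Step 3.} Suppose that $r$ is large and that $u\le C(1+|\xi|)^{-\lambda}$ in $B_{2r}$. We split the integral in Lemma \ref{poho} into three parts.

If both points are in $B_{r/2}$, then $\Pi=\kappa K$, where $\kappa=\frac{2Q}{p+1}-\lambda\ge0$.

If $\xi\in B_{r/2}$ and $|\eta|\ge2r$, then $\Pi=W_\xi K+\frac Q{p+1}K\ge(c-C|\xi|/r)|\eta|^{-\lambda}$. Moreover $r^{-1}\int_{B_{r/2}}|\xi|f\to0$ as $r\to\infty$, uniformly in $j$.

For all the other pairs with $\Pi\ne0$, one of the two points lies in $B_{2r}\setminus B_{r/2}$. They contribute at most $C\int_{B_{2r}\setminus B_{r/2}}fu$ in absolute value.

Altogether,
\begin{equation}\label{bal}
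\kappa\iint_{B_{r/2}\times B_{r/2}}Kff+c\int_{|\eta|>2r}|\eta|^{-\lambda}f\le Cr^{Q-\lambda(p+1)} .
\end{equation}

\emph{Step 4.} We claim that $HR^\lambda\to0$ along the indices for which $R<\infty$. If not, along a subsequence there is a fixed $c_1>0$ such that $r=c_1H^{-1/\lambda}\le R/4$. Then $r\to\infty$, and by \eqref{neck} Step 3 applies. It gives $cH\le CHr^{Q-\lambda p}$, which is impossible for large $j$.

Next, $R=L$ for large $j$. Otherwise $\int_{B_R\setminus B_{R_0}}f=\varepsilon$. But by \eqref{neck} this integral is at most
\[
\int_{B_{2R_0}\setminus B_{R_0}}f+CR_0^{Q-\lambda p}+CR^QH^p+CHR^\lambda .
\]
The last two terms tend to zero, and the first two are less than $\varepsilon/2$ if $R_0$ was chosen large. This proves (a).

In case (b) we have $R=\infty$ and $H=0$, so \eqref{neck} is the stated bound. Letting $r\to\infty$ in \eqref{bal}, for fixed $j$, gives $\kappa=0$. That is, $p=p_\alpha$.
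\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{mp} and Proposition \ref{ext}(d), there are points $(\xi_j,\theta_j)\in\Omega$ at which
\[
\cR\big((\Box-b_*\Lambda)F\big)=(\Box-b_*\Lambda)U\to0 .
\]
Let $u_j,U_j,F_j$ be the left translates for which $\xi_j$ becomes the origin. Along a subsequence, $u_j\to u_\infty$ by Lemma \ref{comp}. The functions $U_j$ are subharmonic, and by Proposition \ref{ext}(a) they are locally uniformly bounded above and away from zero. So we may assume $U_j\to U_\infty$ in $L^1_{\rm loc}$, with
\begin{equation}\label{sand}
\cI(u_\infty^p)\le U_\infty\le u_\infty(\xi),\qquad U_\infty^{p-1}\le C\theta^{-\gamma}.
\end{equation}

For $b=b_*$ all the terms on the right of \eqref{gain} are nonnegative. The kernel of $\cR$ at $(0,\theta_j)$ is bounded below on compact sets. Hence each of these terms tends to zero in $L^1_{\rm loc}$. It follows that $\phi=\log U_\infty$ is pluriharmonic, and that
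\[
(\Box-b_*\Lambda)U_\infty=0,\qquad\beta\,\partial_\theta\phi=0 .
\]
By \eqref{sand}, $\partial_\theta\phi\not\equiv0$. Therefore $\beta=0$, which means $p=p_\alpha$.

Let $o$ and $g$ be associated with $U_\infty$ as in Lemma \ref{point}. The function $g$ is holomorphic, $\re g\ge0$ and $g\not\equiv0$, so $g$ has no zeros. The vector $\hat o=o/\bar g=(1,c,\zeta_c)$ is antiholomorphic. The equation $(\Box-b_*\Lambda)U_\infty=0$ reads
\[
2\re\zeta_c-2|c|^2=b_* .
\]
Taking the Laplacian, we see that $c$ is constant. Then $\zeta_c$ is constant too.

From $\ip Xo=\nu$ we get $\partial\phi=-\nu\ip\cdot{\hat o}/\ip X{\hat o}$. So $U_\infty$ is a multiple of $|\ip X{\hat o}|^{-2\nu}$. Letting $\theta\to0$ in \eqref{sand}, we find that $u_\infty$ is the restriction of this function to $\{\theta=0\}$. Since $u_\infty$ is bounded, $b_*>0$. Thus $u_\infty$ is a multiple of a translated dilate of $\omega$, and the equation fixes the multiple.
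\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: bounded solutions.} Consider kernels $K_j$ with $\alpha_j\to\alpha_0$, $k_j\to1$ uniformly and $\|k_j\|_{C^1(\Sigma)}\le M$. Let $u_j$ be bounded solutions, with exponents $p_j\le p_{\alpha_j}$. We claim that, along a subsequence and after translations and dilations,
\begin{equation}\label{conv}
p_j=p_{\alpha_j},\qquad u_j\to\omega\ \text{ locally uniformly},\qquad u_j\le C(1+|\xi|)^{-\lambda_j}.
\end{equation}
Normalize $u_j$ so that $\sup u_j=1$ and $u_j(0)\ge\frac12$. By Lemmas \ref{morrey} and \ref{comp}, a subsequence converges to a bounded solution of the covariant equation. By Theorem \ref{main2}, $p_j\to p_{\alpha_0}$. By the same theorem and a diagonal argument, suitable translates of $u_j$ converge to a dilate of $\omega$. After a fixed dilation, Proposition \ref{iso}(b) gives \eqref{conv}.

So, for small $\varepsilon_0$, every bounded solution has $p=p_\alpha$ and is $O(|\xi|^{-\lambda})$ at infinity. The matching lower bound was noted in the proof of Lemma \ref{morrey}.

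\emph{Step 2: all solutions are bounded.} Let $u$ be an unbounded solution, and take $u_j$ from Lemma \ref{doubling}. By Lemma \ref{comp}, a subsequence converges to a bounded solution with the same kernel and exponent. By Step 1, $p=p_\alpha$ and the $p$-th power of the limit is integrable. Then Proposition \ref{iso}(a) contradicts \eqref{far}. This proves (i).

\emph{Step 3: uniqueness.} In this step $K_0=|\xi|^{\alpha_0-Q}$ and $p_0=p_{\alpha_0}$. We first determine the bounded solutions of
\begin{equation}\label{lin}
w=p_0K_0(\omega^{p_0-1}w).
\end{equation}
In the ball chart, $\tilde w=w/\omega$ is integrable on $S$ and satisfies $\tilde w=p_0\,\cI\tilde w$. On spherical harmonics of bidegree $(i,l)$, the operator $\cI$ has eigenvalue $(\nu)_i(\nu)_l/((\nu')_i(\nu')_l)$; see \cite[Section 5]{FL}. This equals $1/p_0=\nu/\nu'$ only when $i+l=1$.

So the solutions of \eqref{lin} form a space of dimension $2n+2$. It is spanned by the derivatives $w_1,\dots,w_{2n+2}$ of $\omega$ along translations and dilations. Choose test functions $\varphi_i\in C_c^\infty$ with $\int w_i\varphi_l=\delta_{il}$.

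Suppose that uniqueness fails for a sequence of kernels as in Step 1. Then there are inequivalent solutions $u_j$ and $v_j$, both satisfying \eqref{conv}. The integrals against $\varphi_i$ of a translated dilate of $u_j$ are smooth functions of the $2n+2$ parameters. They converge in $C^1$ to those of $\omega$. By the inverse function theorem, after translations and dilations tending to the identity,
\[
\int u_j\varphi_i=\int\omega\varphi_i=\int v_j\varphi_i\quad\text{for all }i.
\]
The functions $y_j=(u_j-v_j)/\|u_j-v_j\|_\infty$ satisfy $y_j=K_j(V_jy_j)$. Here $0\le V_j\le C(1+|\xi|)^{-2\alpha_j}$, and $V_j\to p_0\omega^{p_0-1}$ locally uniformly. Hence the $y_j$ are equicontinuous and tend to zero at infinity, uniformly in $j$. A subsequence converges to a nonzero bounded solution of \eqref{lin} orthogonal to all the $\varphi_i$. This is impossible.

\emph{Step 4: existence.} This is the usual concentration argument. Let $p=p_\alpha$ and $q=(p+1)/p$. The supremum $S_K$ of $\int fKf$ over $\|f\|_q=1$ is finite by \cite{FS}. Let $f_j\ge0$ be a maximizing sequence. Since the norm of $L^q$ is uniformly smooth, $Kf_j-S_Kf_j^{1/p}\to0$ in $L^{p+1}$.

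Let $\mathcal M$ be the maximal operator and $\mathfrak m(f)=\sup_{\xi,R}R^{Q/q-Q}\int_{B_R(\xi)}f$. Splitting the kernel at an optimal radius gives Hedberg's inequality $Kf\le C(\mathcal Mf)^{1/p}\mathfrak m(f)^{1-1/p}$. Hence $\mathfrak m(f_j)\ge c>0$. After translations and dilations, $f_j$ converges weakly to some $f\ne0$. Along a subsequence $Kf_j\to Kf$ almost everywhere, so $Kf=S_Kf^{1/p}$. Thus a multiple $u\in L^{p+1}$ of $Kf$ satisfies \eqref{I}.

Write $u^{p-1}=V_1+V_2$, where $V_2$ is the restriction to $\{1/L<u<L\}$. Fix $r\in[p+1,\infty)$. For large $L$ the norm of $V_1$ in $L^{Q/\alpha}$ is small, so $v\mapsto K(V_1v)$ is a contraction of both $L^{p+1}$ and $L^r$. Also $K(V_2u)$ lies in both spaces. Hence $u\in L^r$ for all such $r$. By \eqref{I}, $u$ is bounded and continuous. This proves (ii).

\emph{Step 5: symmetry.} Since $u^{p+1}\le C(1+|\xi|)^{-2Q}$, the measure $u^{p+1}d\xi$ has a barycentre in the coordinates $(z,t)$. Left translations are affine, so we may move it to the origin. If $k$ is cylindrical and $G\in U(n)$, then $u(Gz,t)$ is a solution with the same maximum and the same barycentre. By (ii) it coincides with $u$. This proves (iii).
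\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{equiv} it is enough to consider \eqref{I}, and a constant factor in $K$ can be absorbed in $u$. In case (a), $k$ is constant.

In case (b), $K=\Gamma(s)^{-1}\int_0^\infty\tau^{s-1}H_\tau^A\,d\tau$, where $H^A_\tau$ is the heat kernel of $\Delta_A$; see \cite{Fo}. By the explicit formula for the heat kernel, $H_1^A$ depends continuously on $A$ in the Schwartz class. Moreover $H^A_\tau=\tau^{-Q/2}H_1^A\circ\delta_{\tau^{-1/2}}$. Hence $K|_\Sigma$ depends continuously on $(A,s)$ in $C^1(\Sigma)$. It is constant for $(A,s)=(I,1)$. So Theorem \ref{main} applies with $\alpha_0=2$.
\end{proof}

\end{document}
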